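\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cn}{Conjecture}
\newtheorem{hyp}{Hypothesis}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\rb}{\bar r}
\newcommand{\kb}{\bar k}
\newcommand{\tG}{\tilde G}
\newcommand{\tK}{\tilde K}
\newcommand{\tX}{\tilde X}
\newcommand{\tF}{\tilde F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Gal}{Gal}
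\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}

\title{\bf Ihara's lemma for $\GL(n)$ over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an Ihara lemma for the mod $\ell$ cohomology of $\GL(n)$ over a CM field $F$, for every $n$. Suppose that the Galois representation attached to a maximal ideal $\m$ has large image, and that $\ell$ has suitably many places in $F$. Then the $\m$-part of the cohomology vanishes below the expected degree $q_0$, and in degree $q_0$ every irreducible $\GL_n(F_v)$-submodule is generic. Here $v\nmid\ell$ is any place split over the totally real subfield. The level is arbitrary, $v$ need not be banal, and the classes need not lift to characteristic zero. The proof transfers the classes to a definite unitary group in $2n$ variables, by a Koszul complex built from the Galois action on the cohomology of $U(n,n)$.
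\footnote{{\it 2020 Mathematics Subject Classification}: 11F33, 11F75, 11F80.}
\end{abstract}

\section{Introduction}

Ihara's lemma says that the two degeneracy maps from level $N$ to level $Np$ remain independent modulo $\ell$, away from Eisenstein ideals. Ribet used it to raise the level of a modular form, and Wiles used it to pass from minimal to non-minimal $R=\T$ theorems. In higher rank, Clozel, Harris and Taylor \cite{CHT} conjectured that the non-Eisenstein mod $\ell$ automorphic forms on a definite unitary group have only generic irreducible submodules at a split place. Sorensen \cite{So} showed that at banal places, under Taylor--Wiles and multiplicity one hypotheses, this amounts to a global realization of the local Langlands correspondence in families of Emerton and Helm \cite{EH}. Moss \cite{Mo} gave another reformulation. Cases of the conjecture are due to Boyer \cite{Bo} and to Yang \cite{Ya}, and Shimura curves were treated by Diamond--Taylor \cite{DT} and Manning--Shotton \cite{MS}.

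\medskip

Unitary groups only see conjugate self-dual Galois representations. To reach the others one works with $\GL_n$ itself, following Calegari and Geraghty \cite{CG}. Let $F=EF^+$, where $E$ is imaginary quadratic and $F^+$ is totally real of degree $f$. Let $n\geq2$, and let $X_K$ be the locally symmetric space of $\GL_n/F$ of level $K$. Its dimension is $2q_0+l_0$, where
$$q_0=fn(n-1)/2,\qquad l_0=nf-1.$$
Put $\kb=\bar\F_\ell$. To a maximal ideal $\m$ of the Hecke algebra acting on $H^*(X_K,\kb)$, Scholze attaches a semisimple representation $\rb=\rb_\m:\Gamma_F=\Gal(\bar F/F)\to\GL_n(\kb)$. We write $H^i(X_{K^v},\kb)$ for the direct limit over all levels at $v$.

\begin{cn}\label{conj}
Suppose $\rb$ is irreducible. Then $H^i(X_K,\kb)_\m=0$ unless $q_0\leq i\leq q_0+l_0$. For $v\nmid\ell$, every irreducible $\GL_n(F_v)$-submodule of $H^{q_0}(X_{K^v},\kb)_\m$ is generic.
\end{cn}

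The first assertion is the vanishing conjecture of \cite{CG}. The second is Ihara's lemma in this setting. For $n=2$ it is one of the conjectures assumed by Iyengar, Khare and Manning \cite{IKM} in their non-minimal $R=\T$ theorem. When $n=2$ and $F$ is imaginary quadratic we have $q_0=1$, and the congruence subgroup property applies \cite{Kl,CV}. We know of no case in the literature over a CM field with $q_0>1$. The spaces $X_K$ are not algebraic varieties, so the methods used for unitary groups are not directly available.

We prove the conjecture, at places split over $F^+$, under two hypotheses.

\begin{hyp}\label{h1}
The prime $\ell>2n+1$ splits in $E$, and $\zeta_\ell\notin F$. Each local degree $d_v=[F_v^+:\Q_\ell]$ is less than $f/2n$, and some of these degrees add up to $f/2$. Some element of $\Gamma_\Q$ permutes the real places of $F^+$ in cycles of even length.
\end{hyp}

If $F^+/\Q$ is Galois, the last two sentences just say that the number of places of $F^+$ above $\ell$ is even and exceeds $2n$. Let $\tF$ be the Galois closure of $F$ over $\Q$, and let $c$ be complex conjugation.

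\begin{hyp}\label{h2}
The representation $\rb$ is decomposed generic (see 3.1), and for some finite field $k_0\subset\kb$,
$$\SL_n(k_0)\times\SL_n(k_0)\subset(\rb\times\rb^c)(\Gamma_{\tF}),\qquad \rb(\Gamma_F)\subset\kb^\times\GL_n(k_0).$$
\end{hyp}

\begin{thm}\label{main}
Assume Hypotheses \ref{h1} and \ref{h2}, and let $K$ be any neat level.
\begin{itemize}
\item[(1)] $H^i(X_K,\kb)_\m=0$ unless $q_0\leq i\leq q_0+l_0$.
\item[(2)] Let $v\nmid\ell$ be a place of $F$ which is split over $F^+$. Then every irreducible $\GL_n(F_v)$-submodule of $H^{q_0}(X_{K^v},\kb)_\m$ is generic.
\end{itemize}
\end{thm}

Our object is (2), and (1) comes out of the same argument. Nothing is assumed about the residue field of $v$, about $\rb$ locally at $v$ or at $\ell$, or about the level at $\ell$. For example, let $F^+$ be Galois of even degree at least $6$, and take a modular elliptic curve over $F$ which has no CM and is not geometrically isogenous to its complex conjugate. Then the hypotheses hold for all large $\ell$ which split completely in $F$. On the other hand, the hypotheses exclude fields of small degree and conjugate self-dual $\rb$, and we prove nothing in those cases.

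\medskip

Here is an outline of the proof. After a twist, the cohomology of $X_K$ appears in the boundary of the Shimura variety for $U(n,n)$, at the Eisenstein ideal of a sum $\rb_1\oplus\rb_2$. As in \cite{ACC,CN}, ordinary parts at $\ell$ allow us to shift the degree in which it appears. The middle cohomology of the Shimura variety has weight spaces for the action of a wild inertia group, and the boundary only contributes to the two extreme weights. After patching, the lowest cohomology group of $X_K$ embeds in the highest $\Tor$-group of an extreme weight space $M_a$, where $a=nf/2$.

The off-diagonal entries of the Galois representation move one weight space to the next. They are controlled by an Asai Selmer group, which a further twist brings down to rank $a$. This gives a Koszul complex
$$0\to M_0\to M_1^{\oplus a}\to\cdots\to M_{a-1}^{\oplus a}\to M_a\to0,$$
which is exact up to a bounded error, and in which all terms but the last are free. Hence the highest $\Tor$ of $M_a$ embeds, up to that error, in a specialization of $M_0$. The weight of $M_0$ is central, and the Igusa stack identifies this weight space with forms on a \emph{definite} unitary group in $2n$ variables.

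It remains to prove Ihara's lemma for that group, at an Eisenstein ideal and an arbitrary split place. We do so by restricting forms to $U(2n-1)$ and twisting by characters of large $\ell$-power order. This argument comes first, in sections 2 and 3.3. In the last section we deduce a Whittaker expansion principle, level raising, and the classical form of the lemma for $n=2$.

\medskip

Several ideas are borrowed. The passage from reducibility to Selmer classes is Ribet's method, in the form given by Bella\"iche and Chenevier \cite{BC}. Lowering Selmer ranks by twisting follows Mazur and Rubin \cite{MR}. Lemma \ref{typic} is a case of Nekov\'a\v r's method \cite{Ne}. The comparison with the definite group is in the spirit of Xiao--Zhu \cite{XZ}, Yang \cite{Ya} and van Hoften--Sempliner \cite{HS}. The use of derivatives to study restriction to $\GL_{N-1}$ is familiar from branching laws \cite{Pr}.

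\section{Local preliminaries}

In this section $L$ is a $p$-adic field with $p\neq\ell$, uniformizer $\varpi$ and residue field of order $q_L$. We put $G_N=\GL_N(L)$. Representations are smooth and over $\kb$, and $\times$ denotes normalized parabolic induction.

\subsection{Restriction to $G_{N-1}$}

We use the following standard facts \cite[II.5, III.1]{Vi}. A finitely generated admissible representation has finite length. Such a representation is a direct sum of pieces indexed by supercuspidal supports \cite[Theorem 3.2.13]{EH}. For a proper principal congruence subgroup of $\GL_N(\OO_L)$, the representations generated by their fixed vectors form a direct factor of the smooth category, equivalent to modules over the Hecke algebra.

We call a representation of finite length, or the corresponding Hecke module, \emph{degenerate} if it has no generic constituent. Equivalently, its top derivative $\pi^{(N)}$ vanishes.

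Let $\GG_j$ be the compact induction to $G_j$ of a non-degenerate character of the upper unipotent subgroup, chosen to be trivial on the integral points. If $\pi$ has finite length, so do its derivatives, and $\pi|_{G_{N-1}}$ has the Bernstein--Zelevinsky filtration, with graded pieces
\begin{equation}\label{BZ}
|\det|^{1/2}\pi^{(j)}\times\GG_{j-1},\qquad 1\leq j\leq N.
\end{equation}
The piece with $j=N$ is the subrepresentation $\pi^{(N)}\otimes\GG_{N-1}$.

\subsection{Unramified twists}

For a finite-dimensional commutative $\kb$-algebra $R$ and $t\in R^\times$, let $R_t$ be $R$ with $g\in G_{N-1}$ acting by $t^{\mathrm{val}(\det g)}$.

\begin{lem}\label{twist}
Let $\pi$ be a degenerate representation of $G_N$, and let $\sigma$ be a representation of $G_{N-1}$ of finite length. There is a nonzero $P\in\kb[X]$ such that $P(t)$ annihilates $\Hom_{G_{N-1}}(\pi,\sigma\otimes R_t)$ for all $(R,t)$.
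\end{lem}

\begin{proof}
It suffices to treat each piece $\tau\times\GG_{j-1}$ of (\ref{BZ}) and multiply the polynomials. Here $j<N$, and $\tau$ has finite length. By duality and Frobenius reciprocity, the space in question is
$$\Hom_{G_{N-j}\times G_{j-1}}\big(r(\sigma^\vee)\otimes R_t^\vee,\ (\tau\boxtimes\GG_{j-1})^\vee\big),$$
where $r$ is the Jacquet functor. The central element $(\varpi1_{N-j},1)$ satisfies a fixed polynomial on $r(\sigma^\vee)$, and another on the target. So $t^{N-j}$ acts as the ratio of two commuting invertible operators, each of which satisfies a polynomial independent of $(R,t)$.
\end{proof}

\subsection{Spherical vectors as norms}

Suppose now that $q_L\equiv1 \bmod \ell$, and take $q_L^{1/2}=1$ in $\kb$. Let $K=\GL_{N-1}(\OO_L)$, and let $T$ be the spherical Hecke operator of $G_{N-1}$ with Satake transform $\prod_i(1-x_i)$.

\begin{lem}\label{norm}
Let $\pi$ be a representation of $G_N$ of finite length, generated by a spherical eigenvector $\varphi$ with Satake parameter $(1,\ldots,1)$. Let $K'\subset K$ be an open subgroup containing $\SL_{N-1}(\OO_L)$. For large $s$ there is a $\varphi'\in\pi^{K'}$ with $T^s\varphi=\sum_{g\in K/K'}g\varphi'$.
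\end{lem}

\begin{proof}
All constituents of $\pi$, and hence of its derivatives, have supercuspidal support $\{1,\ldots,1\}$. The $K$-invariants of a piece $\tau\times\GG_{j-1}$ are the tensor product of the spherical vectors of the two factors, and $T$ acts by the product of the analogous operators. For $j<N$ the operator on $\tau$ is nilpotent. So $T^s\varphi\in\pi^{(N)}\otimes\GG_{N-1}$ for large $s$. View this vector as a function on $G_{N-1}$. To get $\varphi'$, multiply it by the characteristic function of $\{g:\det g\in\varpi^\Z\det K'\}$.
\end{proof}

\section{Notation and the global setup}

We follow the conventions of \cite{ACC}. The letter $S$ denotes a finite $c$-stable set of places of $F$, and also the set of places of $F^+$ below them. It contains the places above $\ell$ and the primes ramified in $F$. It contains either all or none of the places above any prime that is not split in $E$. Hecke algebras are taken away from $S$, which we enlarge when we change the level. The coefficient ring $\OO$ is the ring of integers of a large enough finite extension of $\Q_\ell$, with residue field $k$. The cyclotomic character is $\epsilon$.

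\subsection{The group $\GL_n$}

An unramified Frobenius at $w\nmid\ell$ is \emph{generic} if its eigenvalues satisfy $\alpha_i\neq q_w\alpha_j$ for $i\neq j$. The corresponding principal series is then irreducible. A mod $\ell$ representation of $\Gamma_F$ is \emph{decomposed generic} if it is unramified and generic at all places above some prime that splits completely in $F$. There are then infinitely many such primes, and the property is stable under twisting.

We write $V_\lambda$ for the dual Weyl module of weight $\lambda$. For non-Eisenstein $\m$, the representation $\rb_\m$ lifts to the derived Hecke algebra of $R\Gamma(X_K,V_\lambda)_\m$, modulo a nilpotent ideal whose exponent depends only on $n$ and $F$. This lift has the following properties.
\begin{itemize}
\item[(G1)] Let $w\nmid\ell$ lie over a prime $p$ split in $E$, with $K_w$ between the pro-$p$ Iwahori and the Iwahori subgroup. Then the characteristic polynomials of elements of the Weil group at $w$ are given by the Hecke operators of the diagonal torus \cite[Theorem 3.1.1]{ACC}.
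\item[(G2)] If $K$ is maximal at $\ell$, then under Hypotheses \ref{h1} and \ref{h2} the lift factors at each place above $\ell$ through the crystalline lifting ring of weight $\lambda$ \cite[Theorem 4.2.15]{CN}.
\end{itemize}

\subsection{The group $U(n,n)$}

Let $\tG/F^+$ be the quasi-split unitary group in $2n$ variables. Let $P=MN_P$ be its Siegel parabolic, so $M=\mathrm{Res}_{F/F^+}\GL_n$. Its locally symmetric spaces $\tX_{\tK}$ have complex dimension $D=n^2f$.

Let $\GU/\Q$ be the similitude group. For each $p$, choose a section $s_p:\Z_p^\times\to\GU(\Q_p)$ of the similitude character as follows. At a split pair of places $(w,w^c)$ it is the scalar $(1,t)$, and at a non-split place it is $\diag(t1_n,1_n)$. If $p$ splits in $E$ we take all the $w$ above one prime of $E$. Our levels will be normalized by $s=\prod s_p$. Then $\tX_{\tK}$ is the Shimura variety of $\GU$ of level $\tK\cdot s(\hat\Z^\times)$. So $\Gamma_\Q$ acts on its cohomology, commuting with the unramified Hecke algebra $\tilde\T$ and with all Hecke operators at split places.

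Let $\m_1$ be a twist of $\m$, with representation $\rb_1$. Put $\rb_2=\rb_1^{c,\vee}\epsilon^{1-2n}$. Let $\m_2$ and $\tilde\m\subset\tilde\T$ be the maximal ideals attached to $\rb_2$ and $\rb_1\oplus\rb_2$. We use four known results.

\begin{itemize}
\item[(U1)] If $\rb_1\oplus\rb_2$ is decomposed generic, then $H^i_c(\tX_{\tK},k)_{\tilde\m}=0$ for $i>D$ and $H^i(\tX_{\tK},k)_{\tilde\m}=0$ for $i<D$, at every level \cite[Theorem 1.1]{CS}. The same follows for any finite coefficient system coming from the level at $\ell$.
\item[(U2)] Let $A$ be an Artinian quotient of $\OO$, and let $\Pi_i=\varinjlim_{K_S}R\Gamma(X_{K^SK_S},A)_{\m_i}$. Only the Siegel stratum of the Borel--Serre boundary contributes at $\tilde\m$, and
$$R\Gamma(\partial\tX_{\tK},V_{\tilde\lambda}\otimes A)_{\tilde\m}=\bigoplus_{i=1,2}R\Gamma\big(\tK_S,V_{\tilde\lambda}\otimes\Ind_{P(F_S^+)}^{\tG(F_S^+)}\Pi_i\big).$$
The induction is unnormalized, and $\tilde\T$ acts through the Satake map. See \cite[\S2.4]{ACC} and \cite[\S4.1]{CN}.
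\item[(U3)] A cuspidal cohomological representation of $\tG$ has a $2n$-dimensional Galois representation $\rho\simeq\rho^{c,\vee}\epsilon^{1-2n}$. It satisfies local-global compatibility at unramified places and above primes split in $E$ \cite[Theorem 2.3.3]{ACC}. At $v|\ell$ let $U_v$ be the integrally normalized Hecke operator of $\diag(\varpi_v1_n,1_n)$ at Siegel parahoric level. If $U_v$ has a unit eigenvalue, then $\rho|_{\Gamma_{F_v}}$ is an extension of two crystalline $n$-dimensional representations. They carry the lower and upper halves of the Hodge--Tate weights. The determinant of the subrepresentation at $\varpi_v$ is the eigenvalue of $U_v$, up to a power of $\epsilon$ \cite[Theorem 3.1.2]{CN}.
\item[(U4)] Let $\tau$ run over the real embeddings of $F^+$, extended to elements of $\Gamma_E$, and put
$$\rho_\mu=\bigotimes_\tau\wedge^n\rho^\tau|_{\Gamma_{\tF}}.$$
Twist the action of $\Gamma_{\tF}$ on the cohomology by a suitable character, made from $\epsilon$ and the action of the centre of $\GU$. Then on an eigenspace of $\tilde\T$ in characteristic zero with representation $\rho$, each $g$ satisfies the characteristic polynomial of $\rho_\mu(g)$. This is the congruence relation \cite{We} together with Chebotarev's theorem. We always use this twisted action.
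\end{itemize}

\subsection{Definite unitary groups}

Let $I/F^+$ be the unitary group of a totally definite Hermitian space of dimension $N=2n$ over $F$. A \emph{form} is a smooth function $I(F^+)\backslash I(\A_{F^+}^\infty)\to\kb$.

\begin{prop}\label{definite}
Let $\varphi\neq0$ be a form which is a Hecke eigenvector at almost all split places, with eigenvalues given by a decomposed generic representation $\bar\rho$. Let $v\nmid\ell$ be a split place. Then the representation of $I(F_v^+)$ generated by $\varphi$ is not degenerate.
\end{prop}

\begin{proof}
Suppose it is degenerate. Then so is the representation generated by any linear combination of adelic translates of $\varphi$. Let $I'\subset I$ be the stabilizer of a nonzero vector. At split places this inclusion is $G_{N-1}\subset G_N$.

\emph{Step 1: a ramified eigensystem on $I'$.} Choose a split place $w\nmid\ell v$ at which $\varphi$ is spherical with generic parameter. Choose a character $\theta\neq1$ of $\OO_w^\times$ with values in $\kb^\times$. The span of $\varphi$ at $w$ contains $\GG_{N-1}$. So it contains a nonzero vector on which $\GL_{N-1}(\OO_w)$ acts by $\theta\circ\det$, and we replace $\varphi$ by this vector. Since $I(F^+)$ is dense in $I(F_w^+)$, we can translate $\varphi$ away from $w$ so that $\varphi(1)\neq0$.

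Then $\varphi|_{I'}$ has a nonzero component in some generalized Hecke eigenspace. Let $\bar s$ be the $(N-1)$-dimensional Galois representation of this eigensystem. The eigensystem lifts to characteristic zero with the Teichm\"uller lift of the type $\theta\circ\det$. By local-global compatibility \cite[Theorem 2.3]{Gu}, some element $\sigma_0$ of inertia at $w$ does not have the eigenvalue $1$ on $\bar s$. Note that $\bar\rho(\sigma_0)=1$.

\emph{Step 2: a polynomial.} Let $\pi$ be the span of $\varphi$ at $v$. Fix a level for $\varphi|_{I'}$ which is a principal congruence subgroup at $v$. Consider the forms on $I'$ which have this level away from $v$, and let $\sigma$ be the direct summand generated by those of the given level at $v$. It has finite length and contains $\varphi|_{I'}$. Let $P$ be the polynomial of Lemma \ref{twist}.

\emph{Step 3: an auxiliary place.} Choose $\alpha\in F^\times$ with $\alpha\alpha^c=1$ which is a unit outside the places above $v$, and is not a root of unity. Let $L_0$ be the splitting field of $\bar\rho\oplus\bar s$. The Kummer map of $\alpha$ from $\Gamma_{L_0(\mu_{\ell^\infty})}$ to $\Z_\ell(1)$ is nonzero. Pick $\sigma_1$ with nonzero image. Applying Chebotarev's theorem to $\sigma_0\sigma_1$, we find split places $y$, outside any given finite set, such that:
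\begin{itemize}
\item $q_y\equiv1\bmod\ell$ and $\bar\rho(\Frob_y)=1$;
\item $\bar s(\Frob_y)$ does not have the eigenvalue $1$;
\item the order of $\alpha$ modulo $y$ is divisible by a prescribed power of $\ell$.
\end{itemize}
Consider the ray class group of $U(1)$ of conductor $y$. The map to it from $k(y)^\times$ has kernel the roots of unity of $F$, and it sends $\alpha$ to a power of $\varpi_v$. So for suitable $y$ there is a homomorphism $\kappa$ from this group onto a cyclic $\ell$-group $\Omega$, such that $\kappa(\varpi_v)$ has order $m>\deg P$.

\emph{Step 4: the contradiction.} Apply Lemma \ref{norm} at $y$, with $K'=\ker(\kappa\circ\det)$. Write $\varphi'=x\varphi$ with $x\in\kb[I(F_y^+)]$. Put $R=\kb[\Omega]$. For $\phi\in\pi$ define an $R$-valued form on $I'$ by
$$\Phi(\phi)(h)=\sum_{g\in K/K'}(x\phi)(hg)\,[\kappa(\det hg)].$$
It has the level fixed in Step 2 away from $v$, including at $y$. After projecting to $\sigma$ we get $\Phi\in\Hom(\pi,\sigma\otimes R_t)$, where $t=[\kappa(\varpi_v)]^{-1}$. So $P(t)\Phi=0$.

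Now $R$ is free over $\kb[t]/(t-1)^m$, and $P\neq0$ in this ring. Hence $\Phi$ takes values in $\sigma\otimes(t-1)R$, and its augmentation vanishes. The augmentation of $\Phi(\varphi)$ is $T^s\varphi|_{I'}$. But $T$ is invertible on the generalized eigenspace of $\bar s$, which is a contradiction.
\end{proof}

\section{The boundary and its weights}

\subsection{A counterexample and its first twist}

Let $q$ be the least degree such that $H^q(X_K,\kb)_\m\neq0$ for some level $K$. For the rest of the proof we suppose that
\begin{equation}\label{absurd}
\text{either $q<q_0$, or $q=q_0$ and Theorem \ref{main}(2) fails at $v_0$.}
\end{equation}
In the first case $v_0$ is any split place prime to $\ell$. We will reach a contradiction in section 6.

By Hochschild--Serre, $H^q(-)_\m$ is left exact in the coefficients, and its value at a given level is the space of invariants in its value at infinite level. Every irreducible mod $\ell$ representation of $\GL_n(\OO_{F,\ell})$ embeds in some $V_\lambda\otimes k$. So we can find a weight $\lambda$, a level which is maximal at $\ell$, and an absolutely irreducible submodule
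\begin{equation}\label{class}
\pi\boxtimes\pi'\subset H^q(X_{K^{v_0v_0^c}},V_\lambda\otimes k)[\m]
\end{equation}
for $\GL_n(F_{v_0})\times\GL_n(F_{v_0^c})$, where $\pi$ is non-generic if $q=q_0$. All this is preserved by twisting with characters.

\begin{lem}\label{first}
There are a prime $u>\ell$ and a twist $\rb_1$ of $\rb$ with the following properties.
\begin{itemize}
\item[(a)] The prime $u$ is split in $E$, unramified in $F$ and prime to $v_0$. All places of $F^+$ above it have even degree.
\item[(b)] A wild inertia group $P_u\subset\Gamma_\Q$ acts on $\rb_1^\tau$ by a character $\chi_\tau$, and on $\rb_2^\tau$ by $\chi_\tau^{-1}$. There is no non-trivial relation $\prod\chi_\tau^{e_\tau}=1$ with all $|e_\tau|\leq2n$.
\item[(c)] For each $\tau$ there is a pro-$u$ element $z_\tau\in\Gamma_{\tF}$ which acts on $\rb_1^\tau\oplus\rb_2^\tau$ as $(\zeta,\zeta^{-1})$, with $\zeta$ of order $u$, and acts trivially on the other conjugates.
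\item[(d)] The image of $\Gamma_{F(\mu_{\ell^\infty})}$ under $\rb_1\oplus\rb_2$ contains $(s,s^{-1})$ for all $s\in\F_\ell^\times$.
\end{itemize}
\end{lem}

\begin{proof}
Hypothesis \ref{h1} gives infinitely many $u$ as in (a). Take $u>(4n+1)^f$, prime to the order of the image of $\rb$, with $\rb$ unramified above $u$. For each $w|u$ in $F^+$, choose a character $\theta_w$ of $(1+u\OO_w)/(1+u^2\OO_w)$ whose Frobenius conjugates are linearly independent over $\F_u$.

We will twist by a character of $\Gamma_{F^+}$ which restricts to $\theta_w^{c_w}$ at each $w$. A relation as in (b) is then a non-trivial linear condition on the vector $(c_w)$ over $\F_u$. There are fewer than $u$ such relations, so all can be avoided. By Grunwald--Wang there is a global character of order $u$ with these restrictions. We may also require it to be non-trivial at exactly one place above some totally split prime. Its conjugates are then independent, which gives (c). For (d), twist further by a Dirichlet character of order $\ell-1$ whose conductor is a new prime.
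\end{proof}

Fix a set $S_1$ containing $v_0$, the places above $u$, and all bad places of the twisted class (\ref{class}). At places $w\nmid\ell$ in $S_1$, fix deep principal congruence subgroups $\tK_w$. We require that the level is neat, that $M\cap\tK_w$ fixes (\ref{class}) for $w\neq v_0$, and that $\Ind(\pi\boxtimes\pi')$ has nonzero $\tK_{v_0}$-invariants. Let $\HH$ be the Hecke algebra of $\tK_{v_0}$. Above $\ell$ we take the Siegel parahoric.

A place $w\notin S_1$ of $F^+$ is \emph{auxiliary} if its residue characteristic $p$ splits in $E$ and $\rb_1$ is generic at both places above $w$. A level $\tK$ is \emph{admissible} if it is as above at $S_1$, lies between the pro-$p$ Iwahori and the Iwahori subgroup at finitely many auxiliary places, and is hyperspecial elsewhere.

\subsection{Ordinary parts and the second twist}

Fix $v|\ell$ and put $z=\diag(\varpi_v1_n,1_n)$. A point of $P\backslash\GL_{2n}(F_v)$ is the row space of an $n\times2n$ matrix. Let $e_i$ be the least valuation of a maximal minor which involves exactly $i$ of the first $n$ columns. The \emph{rank} of the point is the largest $i$ for which $e_i$ is minimal. The ranks $0,\ldots,n$ index the orbits of $\tK_v$.

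Right translation by $z$ replaces $e_i$ by $e_i+i$, so it cannot increase the rank. Thus the functions supported in rank at least $i$ form a filtration of $\Ind\Pi_1$ stable under $\tK_v$ and $z$. The same holds for $\Ind\Pi_2$. Doing this at all $v|\ell$, we get a filtration of the complex in (U2) which is stable under the $U_v$.

\begin{lem}\label{finite}
There is a finite field $k_1$ containing the eigenvalues of all $U_v$ on the mod $\ell$ cohomology of all graded pieces, for all weights and all admissible levels.
\end{lem}

\begin{proof}
Let $\sigma$ be the lowest weight quotient of $V_{\tilde\lambda}|_P$. It is the dual Weyl module of $M$ whose two blocks have as highest weights the two halves of $\tilde\lambda$. Modulo the maximal ideal of $\OO$, the normalized action of $z$ is trivial on $\sigma$ and zero on the kernel. So we may replace $V_{\tilde\lambda}$ by one of the finitely many irreducible mod $\ell$ representations of $M(\OO_{F^+,\ell})$. At a fixed level, each graded piece has finite-dimensional cohomology.

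It remains to remove an auxiliary place $w$. Pass to infinite level for $M$ at $w$. By (G1), a constituent of the cohomology which has pro-$p$ Iwahori invariants lies in the block of an irreducible unramified principal series. This block has no other irreducible object. So a bounded below complex in it vanishes as soon as its derived invariants under the maximal compact subgroup do. Apply this to a generalized eigenspace of $U_v$. It shows that every eigenvalue already occurs at hyperspecial level.
\end{proof}

Enlarge $k_1$ so that it contains all eigenvalues of $\rb_1$. Let $p_0\notin S_1$ be a decomposed generic prime for $\rb_1$, and let $p'$ be a large prime. Consider the field generated by $\mu_{p'}$ and the $p'$-th roots of $p_0$ and of the primes below $S_1$. It is linearly disjoint from the Galois closure of the splitting field of $\rb_1\oplus\bar\epsilon$. So there is a decomposed generic prime $p\equiv1\bmod p'$ modulo which none of those primes is a $p'$-th power.

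Let $\chi$ be a Dirichlet character of conductor $p$ and order $p'$. \emph{We replace $\rb_1$ by $\rb_1\otimes\chi$}, and so $\rb_2$ by $\rb_2\otimes\chi^{-1}$. We put $S_2=S_1\cup\{w|p\}$, and use pro-$p$ Iwahori level above $p$. Lemma \ref{first} remains true. For $w$ in $S_1$ or above $p_0$, the element $y_w=\chi(\Frob_w)$ has order $p'$ in $\kb^\times/k_1^\times$. Consequently $\rb_1\oplus\rb_2$ is decomposed generic, and
\begin{equation}\label{disjoint}
\text{$\rb_1|_{\Gamma_{F_w}}$ and $\rb_2(i)|_{\Gamma_{F_w}}$ have no common constituent, for $w\in S_2$ and $i\in\Z$.}
\end{equation}

Let $J$ be a set of $\ell$-adic places of $F^+$, and put $h_J=n^2\sum_{v\in J}d_v$. A subscript $J$ will denote the summand of the $\tilde\m$-part on which the residual eigenvalues of $U_v$ lie in $k_1^\times y_v^{n}$ for $v\in J$, and in $k_1^\times y_v^{-n}$ for $v\notin J$. At an admissible level we have a triangle $C_!\to C_*\to B$, where
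$$C_!=R\Gamma_c(\tX_{\tK},V_{\tilde\lambda})_J[D],\quad C_*=R\Gamma(\tX_{\tK},V_{\tilde\lambda})_J[D],\quad B=R\Gamma(\partial\tX_{\tK},V_{\tilde\lambda})_J[D].$$
By (U1), $C_!$ has Tor-amplitude $\leq0$ and $C_*$ has Tor-amplitude $\geq0$. In particular $H=H^0(C_*)$ is free over $\OO$. Tensor products of complexes will always be derived.

\begin{lem}\label{boundary}
For an Artinian quotient $A$ of $\OO$ we have $B\otimes A=B_1\oplus B_2$, where
$$B_1=R\Gamma\Big(\tK_{S\setminus\ell},\ \Ind_{P(F^+_{S\setminus\ell})}^{\tG(F^+_{S\setminus\ell})}R\Gamma\big(\GL_n(\OO_{F,\ell}),V_{\lambda_1}\otimes\Pi_1\big)\Big)[h_J].$$
The same holds for $B_2$, with $\lambda_2$, $\Pi_2$ and the shift $D-h_J$. The weights $\lambda_{i,\tau}$ and $\lambda_{i,\tau c}^\vee$ are the two halves of $\tilde\lambda_\tau$, up to an order and an additive constant which do not depend on $\tilde\lambda$.
\end{lem}

\begin{proof}
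Let $g\in\GL_{2n}(\OO_v)$, and suppose that $g$ and $gz$ both have rank $i$. Then $gz=bg'$ with $g'\in\GL_{2n}(\OO_v)$ and $b\in P$, and the lower and upper blocks of $b$ have determinants of valuation $i$ and $n-i$. So the twist by $\chi$ has multiplied $U_v$ by $y_v^{2i-n}$ on the $i$-th graded piece of $\Ind\Pi_1$, and by $y_v^{n-2i}$ on that of $\Ind\Pi_2$. By Lemma \ref{finite}, only one piece of each survives in $B$. For $\Pi_1$ it has rank $n$ at $v\in J$ and rank $0$ at $v\notin J$. For $\Pi_2$ it is the opposite one.

We compute these two pieces as in \cite[\S2.3]{CN}. After inverting $U_v$, we may replace $\tK_v$ by $P(\OO_v)$ and $V_{\tilde\lambda}$ by $\sigma$. The piece of rank $n$ is the space of $\Pi_i$-valued functions on $N_P(\OO_v)$. Its derived $N_P(\OO_v)$-invariants are $\Pi_i$ with the two blocks exchanged, and $U_v$ is invertible on them. The piece of rank $0$ gives $R\Gamma(P(\OO_v),\sigma\otimes\Pi_i)$ by Shapiro's lemma. Here $U_v$ is nilpotent on $H^j(N_P(\OO_v),A)$ for $j<n^2d_v$. It is invertible on the top group, on which $M(\OO_v)$ acts by an algebraic character. The total shift for $\Pi_1$ is therefore $D-n^2\sum_{v\notin J}d_v=h_J$.
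\end{proof}

Given $J$, we choose $\tilde\lambda$ so that $V_{\lambda_1}\otimes k=V_\lambda\otimes k$. We are free to add an integer $m_\tau$ to the first half of $\tilde\lambda_\tau$, provided it is divisible by $q_v-1$ for all $v|\ell$. We take the $m_\tau$ large and far apart.

\begin{lem}\label{cusp}
The space $H[1/\ell]$ is cuspidal, and each Galois representation $\rho$ occurring in it is irreducible. There is a partition $\{J_1,J_2\}=\{J,J^{c}\}$ of the $\ell$-adic places of $F^+$, where $J^c$ is the complement of $J$, such that at both places above $v\in J_i$ every such $\rho$ has a subrepresentation lifting $\rb_i$.
\end{lem}

\begin{proof}
A unit $x\in\OO_{F^+}^\times$ acts on $V_{\lambda_i}$ by $\prod_\tau\tau(x)^{\pm nm_\tau+O(1)}$. This character has infinite order, whereas a subgroup of finite index acts trivially on cohomology. So a fixed power of $\ell$ kills $H^*(B\otimes A)$ for all $A$, and $B[1/\ell]=0$. Thus $H[1/\ell]$ is interior and comes from the discrete spectrum. A residual representation at $\tilde\m$ would have self-associate cuspidal support on the Siegel Levi. Then $\rb^{c,\vee}$ would be a twist of $\rb$, contrary to Hypothesis \ref{h2}.

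At $v|\ell$, a lift of Frobenius has eigenvalues in $k_1^\times y_v$ on $\rb_1$, and in $k_1^\times y_v^{-1}$ on $\rb_2$. On the subrepresentation of (U3), its determinant lies residually in $k_1^\times y_v^{\pm n}$, with a sign depending only on whether $v\in J$. This gives the last assertion at $v$. At $v^c$ it follows from the polarization.

If $\rho$ were reducible, it would be $\rho'\oplus\rho'^{c,\vee}\epsilon^{1-2n}$ with $\rho'$ lifting $\rb_1$. At each $\tau$ the Hodge--Tate weights of $\rho'$ would be the lower or the upper half. The weights of $\det\rho'$ at $\tau$ and $\tau c$ would then add up to $\pm nm_\tau+O(1)$. For an algebraic Hecke character this sum is independent of $\tau$, so we have a contradiction.
\end{proof}

\subsection{The extreme weights and the central weight}

The pro-$u$ group $P_u$ acts on our complexes. For a character $\nu$, we write $(-)^\nu$ for the isotypic summand. The twist in (U4) does not affect this action. Indeed, the pro-$u$ units in the centre of $\GU(\Q_u)$ act through $\det(\rb_1\oplus\rb_2)$, hence trivially.

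The characters of $P_u$ in $\rho_\mu$ are $\prod_\tau\chi_\tau^{2k_\tau-n}$ with $0\leq k_\tau\leq n$. They are distinct by Lemma \ref{first}. The \emph{extreme} ones are $(\prod\chi_\tau)^{\pm n}$.

\begin{lem}\label{pink}
The group $P_u$ acts on $B_1$ by one extreme character, and on $B_2$ by the other.
\end{lem}

\begin{proof}
By d\'evissage we may take trivial coefficients and pass to deeper level. The Siegel stratum lies over the zero-dimensional cusps. By Pink's theorem \cite[Theorem 4.2.1]{Pi}, the Galois action on its cohomology at infinite level factors through the cyclotomic character $\Gamma_\Q\to\hat\Z^\times$. An element $t$ acts by the central element $\diag(t1_n,1_n)^{\pm1}$ of the Levi subgroup of $\GU$.

Let $t\in1+u\Z_u$. The element $s_u(t)$ acts trivially at our levels. Its ratio with $\diag(t1_n,1_n)$ is the scalar of $\GL_n(F\otimes\Q_u)$ which is $t$ above one prime of $E$ and $1$ above the other. This scalar acts on $\Pi_i$ through $\det\rb_i$. The resulting characters of $P_u$ are $(\prod\chi_\tau)^{\pm n}$, with opposite signs for $i=1,2$.
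\end{proof}

Frobenius at $u$ permutes the $\tau$ in cycles of even length. Let $\Phi$ consist of every second element of each cycle. Let $\nu_0$ be the character with $k_\tau=n$ for $\tau\in\Phi$ and $k_\tau=0$ otherwise.

\begin{prop}\label{central}
The $\HH$-module $H^{\nu_0}\otimes\kb$ has no nonzero degenerate submodule. The same holds for $\nu_0^{-1}$.
\end{prop}

\begin{proof}
Exchanging $\Phi$ with its complement inverts $\nu_0$, so it suffices to treat $\nu_0$. Put $G=\GU_{\Q_u}$. Its dual group is $\mathbb G_m\times\prod_\tau\GL_{2n}$. On the stack of $L$-parameters, let $\mathcal L$ and $\mathcal V_\tau$ be the tautological bundles. Let $\mathfrak s$ be the open and closed locus where $P_u$ acts trivially on $\mathcal L$, and where $\mathcal V_\tau=\mathcal V_\tau^+\oplus\mathcal V_\tau^-$ with $P_u$ acting by $\chi_\tau^{\pm1}$ on two summands of rank $n$.

The locus $\mathfrak s$ defines an idempotent in the integral Bernstein centre. By (U3) and \cite[Theorem IX.7.4]{FS}, this idempotent is the identity on $H$. By (U1), pullback to a deeper level is injective in degree $D$. So $H^{\nu_0}\otimes\kb$ embeds in a sum of copies of $H^D(\mathrm{Sh}_{K^u},\kb)_{\mathfrak s}^{\nu_0}$. Here $\mathrm{Sh}_{K^u}$ is the Shimura variety of $\GU$ with infinite level at $u$ and a deep level at $\ell$.

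By \cite[\S8]{DHKZ}, the Igusa stack gives a sheaf $\mathcal F$ on $\mathrm{Bun}_G$ with
$$R\Gamma(\mathrm{Sh}_{K^u},\kb)[D]\simeq i_1^*T_\mu\mathcal F.$$
This isomorphism is equivariant for $G(\Q_u)$, for inertia at $u$, and for the Hecke algebra away from $u$. The stalks of $\mathcal F$ are the cohomologies of the Igusa varieties. Under the spectral action \cite[Theorem X.0.1]{FS}, the functor $T_\mu$ with its Weil group action corresponds to the bundle $\mathcal L\otimes\bigotimes_\tau\wedge^n\mathcal V_\tau$. (With the opposite sign convention it is the dual bundle, which makes no difference below.) Over $\mathfrak s$, the $\nu_0$-part of this bundle is
$$\mathcal L\otimes\bigotimes_{\tau\in\Phi}\det\mathcal V_\tau^+\otimes\bigotimes_{\tau\notin\Phi}\det\mathcal V_\tau^-\ \simeq\ \mathcal L\otimes\bigotimes_{\tau\in\Phi}\det\mathcal V_\tau.$$
The isomorphism is given by a lift of Frobenius, which carries each $\mathcal V_\tau^-$ to the next one in its cycle.

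The right side comes from a character of the dual group. It therefore acts on $\mathrm{Bun}_G$ as translation by a central cocharacter. Hence $H^D(\mathrm{Sh}_{K^u},\kb)^{\nu_0}_{\mathfrak s}$ is a Hecke-equivariant direct summand of $H^0$ of the basic Igusa variety. By \cite[Theorem 6.30]{RZ}, this is a finite sum of spaces of forms on the similitude group of a definite Hermitian space.

If there is a nonzero degenerate submodule, then the largest one is stable under $\tilde\T$ and contains a vector killed by $\tilde\m$. This gives an eigenform on the definite similitude group which generates a degenerate representation at $v_0$. Some translate of it has nonzero restriction to the unitary group. Since $\rb_1\oplus\rb_2$ is decomposed generic, this contradicts Proposition \ref{definite}.
\end{proof}

\section{The Galois action in the middle degree}

We fix $J$, and with it $\tilde\lambda$, $J_1$ and $J_2$. Put $W_1=\Hom(\rb_2,\rb_1)$ and $W_2=\Hom(\rb_1,\rb_2)$. Both are absolutely irreducible, even on $\Gamma_{\tF}$.

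\subsection{Auxiliary places}

Let $w\notin S_2$ be a place of $F^+$ lying below a place of $F$ of degree one. We say that $w$ has \emph{level} $j\geq1$ if $q_w\equiv1\bmod\ell^j$. It has \emph{type} $i\in\{0,1\}$ if moreover $\rb_1(\Frob_w)$ and $\rb_2(\Frob_w)$ each have $n$ distinct eigenvalues, exactly $i$ of which are shared. Such places are auxiliary.

\begin{lem}\label{cheb}
Fix $j$, and let $W$ be $W_1$ or $W_2$.
\begin{itemize}
\item[(a)] Given nonzero classes in $H^1(F,W)$ and $H^1(F,W^\vee(1))$, there are infinitely many places of level $j$ and type $1$ at which both are nonzero.
\item[(b)] A nonzero class in $H^1(F,\ad\rb(1))$ or in $H^1(F,\mu_{\ell^j})$ is nonzero at infinitely many places of level $j$ and type $0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $L$ be the splitting field of $\rb_1\oplus\rb_2$ and $\mu_{\ell^j}$. The commutator subgroup of $\Gal(L/F)$ is $\SL_n(k_0)^2$. We claim that $H^1(\Gal(L/F),-)$ vanishes on all modules involved. For $W$ and $W^\vee(1)$, the element $z_\tau$ with $\tau=1$ is central and acts by a scalar different from $1$. For $\ad^0\rb(1)$ we use $H^1(\SL_n(k_0),\mathfrak{sl}_n)=0$, which holds because $\ell\geq7$ and $\ell\nmid n$ \cite{CPS}. For $k(1)$ and $\mu_{\ell^j}$ we use that $\SL_n(k_0)$ is perfect and $\bar\epsilon\neq1$. So the classes restrict to nonzero homomorphisms on $\Gamma_L$, and their images span the module when it is irreducible.

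Let $\omega$ generate $\F_\ell^\times$, and put $m=\lfloor n/2\rfloor$. Let $g\in\SL_n(\F_\ell)$ have eigenvalues $\omega^{\pm1},\ldots,\omega^{\pm m}$, together with $1$ if $n$ is odd. By Lemma \ref{first}, there is a $\sigma_0\in\Gamma_{F(\mu_{\ell^j})}$ with image $(\zeta g,\zeta^{-1}g)$, and another with image $(\omega^mg,\omega^{-m}g)$. Since $4m<\ell-1$, these have type $0$ and type $1$ respectively.

In each case the module has nonzero $\sigma_0$-coinvariants. The $\sigma_1\in\Gamma_L$ for which a given cocycle vanishes at $\sigma_0\sigma_1$ in these coinvariants form at most one coset of a subgroup of index at least $\ell$. Two such cosets cannot cover $\Gamma_L$. Now apply Chebotarev's theorem.
\end{proof}

\subsection{Selmer groups and the third twist}

Let $\OO_0$ be a coefficient ring for everything so far, with uniformizer $\varpi_0$. For large $j$, take $\OO\supset\OO_0[\zeta_{\ell^j}]$ and put $t=\zeta_{\ell^j}-1$. Let $e$ be maximal with $t^e|\varpi_0$, and put
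$$R=\OO/t^e.$$
Then $R$ is free over $k[t]/t^e$, and $V_{\lambda_1}\otimes R=(V_\lambda\otimes k)\otimes_kR$. Moreover $e\to\infty$ as $j\to\infty$.

Let $\psi:\Gamma_{F^+}\to\langle1+t\rangle$ be a character which is unramified outside a finite set $\Sigma$ disjoint from $S_2$. Let $\Sel_i$ be the group of classes in $H^1(\Gamma_{F,S_2\cup\Sigma},W_i\otimes R(\psi^{\pm2}))$ which vanish at the $\ell$-adic places not above $J_i$. The sign is $+$ for $i=1$ and $-$ for $i=2$. At a place of type $0$ all local cohomology vanishes, so adding such places to $\Sigma$ does not change $\Sel_i$. Put
$$a_i=\max(h_{J_i}-q_0,0)+\max(h_{J_i}-q_0-nf,0).$$

\begin{prop}\label{selmer}
There is a constant $A_0$, independent of $j$, with the following property. One can choose $\Sigma$, consisting of places of type $0$ or $1$, and $\psi$, such that for $i=1,2$ the module $X_i=\Hom_R(\Sel_i,R)$ is generated by $A_0$ elements, and $tX_i$ lies in a submodule generated by $a_i$ elements.
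\end{prop}

\begin{proof}
Each $W_i$ has two extensions to $\Gamma_{F^+}$, which are twists of an Asai representation. Cohomology over $F$ is the sum of their cohomologies over $F^+$. On one extension all complex conjugations have trace $-n$, and on the other they have trace $n$. Let $W$ be one of these four modules.

At $w\in S_2$ the local $H^0$ and $H^2$ vanish, by (\ref{disjoint}). So the local $H^1$ is zero for $w\nmid\ell$, and has dimension $n^2d_w$ for $w|\ell$. At a place of type $1$ the local $H^1$ is the plane $\Hom(\Gamma_{F_w},k)$. Impose a line $L_w$ as the local condition at finitely many places of type $1$. By the Greenberg--Wiles formula, the dimensions of the Selmer group of $W$ and of its dual Selmer group differ by
$$h_{J_i}-fn(n\mp1)/2,$$
that is, by $h_{J_i}-q_0$ or by $h_{J_i}-q_0-nf$.

Suppose both groups are nonzero. By Lemma \ref{cheb}(a), there is a new place $w$ of type $1$ and level $j$ at which both map onto the unramified line. By Poitou--Tate duality, relaxing the condition at $w$ does not enlarge the Selmer group. So replacing the unramified line by any other line lowers its dimension by one. We repeat this until one of the two groups vanishes. The Selmer group then has the least dimension the formula allows. Do this for each of the four modules, and let $\Sigma_1$ be the set of all places used. Its size is bounded independently of $j$.

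For each $W$, the Selmer group has this least dimension for some choice of lines $(L_w)_{w\in\Sigma_1}$. This is guaranteed by the non-vanishing of a minor of the map from the relaxed Selmer group to $\bigoplus_wH^1(F_w,W)/L_w$. On ramified lines, the minor is a nonzero polynomial of degree at most one in each slope. The product of the four polynomials has degree at most $4<\ell$ in each slope. So there are ramified $\F_\ell$-rational lines $L_w$ which work for all four modules.

Consider the finite group of classes in $F^{+\times}/F^{+\times\ell^j}$ whose valuation is divisible by $\ell^j$ outside $\Sigma_1$. By Lemma \ref{cheb}(b), it injects into $\prod_{w\in\Sigma_0}k(w)^\times/\ell^j$ for a finite set $\Sigma_0$ of places of type $0$. By class field theory, any local characters of exponent $\ell^j$ at $\Sigma_1$ then extend to a global character unramified outside $\Sigma=\Sigma_0\cup\Sigma_1$. So we may choose $\psi=(1+t)^\kappa$, with $\kappa:\Gamma_{F^+}\to\Z/\ell^j$, such that $\kappa\bmod\ell$ spans $L_w$ for every $w\in\Sigma_1$.

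By flatness we may replace $R$ by $k[t]/t^e$. The global and the $\ell$-adic $H^0$ vanish, so $\Sel_i[t^m]$ is the Selmer group with coefficients modulo $t^m$. For $m=1$ it is the relaxed Selmer group, whose dimension is bounded independently of $j$. This bounds the number of cyclic summands of $\Sel_i$. The number of summands of length at least $2$ is the dimension of the space of mod $t$ classes which lift modulo $t^2$. Such a class has zero cup product with $\kappa$ at each $w\in\Sigma_1$, so it lies in $L_w$. Hence there are at most $a_i$ such summands.
\end{proof}

Our \emph{base level} is the admissible level which is pro-$p$ Iwahori at the places in $(S_2\setminus S_1)\cup\Sigma$, and hyperspecial outside $S_2\cup\Sigma$. Twist the class (\ref{class}) by $\psi$ as well, induce it at $v_0$, and take $\tK_{v_0}$-invariants. By Lemma \ref{boundary} we get, at the base level, an $\HH$-submodule
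\begin{equation}\label{Y}
Y\subset H^{q-h_J}(B_1),\qquad\text{with coefficients }A=R.
\end{equation}
It is nonzero and free over $R$, and it is degenerate if $q=q_0$. The algebra $\tilde\T$ acts on it by the homomorphism $\xi:\tilde\T\to R$ attached to $\rb_1\psi\oplus\rb_2\psi^{-1}$.

\subsection{The off-diagonal entries}

Let $Q$ be a finite set of further places of type $0$. Put $\Delta_Q=\prod_{w\in Q}(k(w)^\times\otimes\Z_\ell)^{2n}$. At $Q$ take the usual Taylor--Wiles level, which is the kernel of the map from the Iwahori subgroups to $\Delta_Q$. Localize at an ordering of the Frobenius eigenvalues. We keep the names $C_!$, $C_*$, $B$ and $H$, adding a subscript $Q$ when necessary.

These complexes are perfect over $\OO[\Delta_Q]$, and their derived coinvariants are the complexes of base level. This is the standard comparison \cite[\S6.5]{ACC}. It only concerns smooth representations of $\GL_{2n}(F_w)$ for $w\in Q$, so it commutes with all operators away from $Q$.

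Let $T$ be the image of $\tilde\T[\Delta_Q]$ in $\End(H)$. We may assume $T\neq0$, since otherwise the statements below are trivial. It is local, reduced and $\OO$-flat. By \cite[Theorem 1.4.4]{BC} there is a representation $\rho:\Gamma_F\to\GL_{2n}(T[1/\ell])$ with
$$\rho(T[\Gamma_F])=\begin{pmatrix}M_n(T)&M_n(\fb_1)\\M_n(\fb_2)&M_n(T)\end{pmatrix},$$
where the $\fb_i\subset T[1/\ell]$ are finite $T$-modules. They are faithful, by the irreducibility in Lemma \ref{cusp}. The ideal of reducibility is $\mathcal I=\fb_1\fb_2$.

\begin{lem}\label{delta}
\begin{itemize}
\item[(a)] The upper left block of $\rho$ is a deformation of $\rb_1$ to $T/\mathcal I$. Above $\ell$ it factors through crystalline lifting rings of a regular weight independent of $Q$. Above $Q$, inertia acts through the diamond operators.
\item[(b)] For each $i$ there are $b_1,\ldots,b_{a_i}\in\fb_i$ and $\delta\in\tilde\T[\Delta_Q]$ such that $\delta\fb_i\subset\sum_sTb_s$ and $\xi(\delta)=t^{A_0}$. Here $\xi$ is trivial on $\Delta_Q$.
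\end{itemize}
\end{lem}

\begin{proof}
Let $v$ lie above $J_i$. By (\ref{disjoint}), the residual projector onto $\rb_i$ lifts to an idempotent in $\rho(T[\Gamma_{F_v}])$. It is conjugate to the standard idempotent by a unit of $\rho(T[\Gamma_F])$. At each point of $T[1/\ell]$, its image is the subrepresentation of Lemma \ref{cusp}. So after this conjugation $\rho|_{\Gamma_{F_v}}$ is block triangular. Its diagonal blocks are representations over $T$ which are crystalline of fixed weight at each point. As $T$ is reduced and flat, this gives (a) at $\ell$. The statement at $Q$ follows from (U3).

For (b), put $R'=T\otimes_{\tilde\T[\Delta_Q],\xi}R$, which is a quotient of both $T$ and $R$. Over $R'$ the trace of $\rho$ is that of $\rb_1\psi\oplus\rb_2\psi^{-1}$. By \cite[Theorem 1.5.5]{BC}, the module $\Hom_T(\fb_i,R')$ injects into $H^1(W_i\otimes R'(\psi^{\pm2}))$. By the triangular form, these classes vanish at the $\ell$-adic places not above $J_i$. Embedding $R'$ in $R$ as a module, we get an injection into $\Sel_i$. Since $R$ is self-injective, $\fb_i\otimes_TR'$ is a quotient of $X_i$.

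So we can choose the $b_s$ such that $(\fb_i/\sum Tb_s)\otimes_TR'$ is killed by $t$ and has $A_0$ generators. The Fitting ideal of $\fb_i/\sum Tb_s$ then contains an element $\delta'$ with image $t^{A_0}$ in $R'$. Finally, $\tilde\T[\Delta_Q]$ surjects onto $T\times_{R'}R$. Let $\delta$ be a lift of $(\delta',t^{A_0})$.
\end{proof}

\subsection{Moving between weight spaces}

\begin{lem}\label{typic}
For each point $x:T\to\bar\Q_\ell$, the representation $H_x$ of $\Gamma_{\tF}$ is a direct sum of copies of $\rho_{x,\mu}$.
\end{lem}

\begin{proof}
We first show that the Lie algebra $\mathfrak g$ of the Zariski closure of $\Gamma=\rho_x(\Gamma_F)$ contains $\mathfrak{sl}_{2n}$. It is reductive, as $\rho_x$ is irreducible. The map from $\Gamma$ to the image of $\rb_1\oplus\rb_2$ has pro-$\ell$ kernel. So $z=\rho_x(z_1)$ has order $u$, and by Schur--Zassenhaus its centralizer in $\Gamma$ still surjects onto the residual image. Hence the two off-diagonal blocks of $\mathfrak{gl}_{2n}$ defined by $z$ are irreducible under this centralizer. If $\mathfrak g$ contains one of them, then it contains the other, because the trace form is non-degenerate on $\mathfrak g$. In that case $\mathfrak g\supset\mathfrak{sl}_{2n}$.

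Otherwise $z$ centralizes $\mathfrak g$. It then has finitely many conjugates in $\Gamma$, and by Dicman's lemma they generate a finite group $\langle z\rangle\ltimes P'$, with $P'$ an $\ell$-group. Since $\ell>2n$, the group $P'$ is diagonalizable. Since $u>2n$, the element $z$ fixes each of its characters, so it commutes with $P'$. It follows that $z$ is central in $\Gamma$. This contradicts irreducibility.

Let $\mathbf G$ be the Zariski closure of $\Gamma_{\tF}$ acting on $\bigoplus_\tau\rho_x^\tau\oplus H_x$. Taking commutators with the $z_\tau$, we see that its image in $\prod_\tau\GL_{2n}$ contains $\mathbf S=\prod_\tau\SL_{2n}$. By Levi's theorem $\mathbf S$ lifts to $\mathbf G$. The relation (U4) holds on all of $\mathbf G$. So the weights of $\mathbf S$ on $H_x$ are among those of the minuscule representation $\rho_\mu$, and $H_x|_{\mathbf S}$ is a sum of copies of $\rho_\mu$.

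We have $\mathbf G=\mathbf S\mathbf Z$, where $\mathbf Z$ is the subgroup acting by scalars on all $\rho_x^\tau$. By (U4), the operators $\rho_\mu(g)^{-1}g$ on $H_x$, for $g\in\mathbf Z$, form a unipotent group normalized by $\mathbf S$. It remains to show that this group is trivial. If not, its Lie algebra has a nonzero vector $X$ of weight zero, because the weights of $\End(H_x)$ lie in the root lattice. Take $g\in\mathbf Z$ mapping to $\exp X$, and a general element $s$ of the diagonal torus of $\mathbf S$. Then $\rho_\mu(sg)$ has distinct eigenvalues, but $sg$ is not semisimple on $H_x$. This contradicts (U4).
\end{proof}

Let $\cA=\rho_\mu(T[\Gamma_{\tF}])$. Since $H$ is torsion free, the lemma shows that $H$ is an $\cA$-module.

Put $a=nf/2$. Choose a chain of characters $\nu_0,\nu_1,\ldots,\nu_a=(\prod\chi_\tau)^n$ as follows. Each step raises one $k_\tau$ by one, and we finish with one $\tau$ before starting the next. Conjugating each $\rho^\tau$ by a unit of its image algebra, we may assume that $P_u$ acts diagonally. Choose one standard basis vector of $\rho_\mu$ of each weight $\nu_i$, and let $E_{ij}$ be the corresponding matrix units. The weights $\nu_0$ and $\nu_a$ have multiplicity one, so $E_{00}$ and $E_{aa}$ are their isotypic projectors.

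\begin{lem}\label{ladder}
The algebra $\cA$ contains all $E_{ii}$, and it contains $\fb_1E_{i+1,i}$ and $\fb_2E_{i,i+1}$ for $0\leq i<a$.
\end{lem}

\begin{proof}
The isotypic projectors $e_i$ of the $\nu_i$ lie in $\cA$. The entries of $e_i\cA e_i$ lie in $T$. Modulo the maximal ideal, $e_i\rho_\mu e_i$ is the representation
$$\bigotimes_\tau\wedge^{k_\tau}\rb_1^\tau\otimes\wedge^{n-k_\tau}\rb_2^\tau.$$
All factors but at most one are characters, so it is absolutely irreducible by Hypothesis \ref{h2}. By Nakayama's lemma, $e_i\cA e_i$ is the full matrix algebra over $T$.

It follows that $e_{i+1}\cA e_i$ consists of all matrices with entries in some submodule $\fb'\subset\fb_1$. Suppose a nonzero map $\beta:\fb_1\to k$ kills $\fb'$. It defines a non-split extension of $\rb_2$ by $\rb_1$, which remains non-split on $\Gamma_{\tF}$ because $W_1$ has no invariants there. Let $\tau$ be the embedding used in this step. Up to an invertible factor, $\beta(e_{i+1}\rho_\mu(g)e_i)$ is the action on $\wedge^{k_\tau}\rb_1^\tau\otimes\wedge^{n-k_\tau}\rb_2^\tau$ of the value at $g$ of the cocycle in $W_1^\tau$. This action is faithful, because $k_\tau<n$. So the cocycle vanishes on $\Gamma_{\tF}$, which is a contradiction. Hence $\fb'=\fb_1$. The proof for $\fb_2$ is the same.
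\end{proof}

\section{Proof of the main result}

\subsection{Patching}

Write $h=h_J$, and assume
\begin{equation}\label{range}
0<h-q<l_0.
\end{equation}
Choose $j$ so large that $e>2A_0(a+1)^2$, and choose $\psi$ by Proposition \ref{selmer}. Let $\nu$ be the extreme character by which $P_u$ acts on $B_1$.

By Lemma \ref{cheb}(b), there are sets $Q_m$ of places of type $0$ and level $m$, all of the same size $r$, such that $H^1(\Gamma_{F,S_2\cup\Sigma},\ad\rb(1))$ injects into the local cohomology above $Q_m$. Put
$$\Lambda=R[[\Z_\ell^{2nr}]].$$
This is a Cohen--Macaulay local ring of dimension $2nr$, and it surjects onto each $R[\Delta_{Q_m}]$. Fix a non-principal ultrafilter. Take minimal complexes for $C_{!,Q_m}\otimes R$ and the others, and pass to the ultralimit modulo each open ideal of $\Lambda$. We obtain a triangle of perfect $\Lambda$-complexes
$$C_{!,\infty}\to C_{*,\infty}\to B_\infty.$$
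Applying $\otimes_\Lambda R$ recovers the triangle of base level with coefficients in $R$. The algebra $\HH$ acts on this triangle, and so does any sequence of elements of the algebras $\tilde\T[\Delta_{Q_m}][\Gamma_{\tF}]$.

Let $H_\infty$ be the image of $H^0(C_{!,\infty})$ in $H^0(C_{*,\infty})$. Suppose an operator kills $H_{Q_m}$. Then its composite with $C_{!,Q_m}\to C_{*,Q_m}$ is zero in the derived category, since the source lies in degrees $\leq0$ and the target in degrees $\geq0$. Hence $\prod_m\cA_{Q_m}$ acts on $H_\infty$, commuting with $\Lambda$ and $\HH$. Let $T_\infty\subset\End_\Lambda(H_\infty)$ be the image of $\prod T_{Q_m}$, and let $\mathcal I_\infty$ be the image of $\prod\mathcal I_{Q_m}$.

\begin{lem}\label{small}
The $\Lambda$-modules $H^*(B_\infty^\nu)$ and $H_\infty/\mathcal I_\infty H_\infty$ have support of codimension at least $l_0$.
\end{lem}

\begin{proof}
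Consider the deformations of $\rb_1$ which are unramified outside $S_2\cup\Sigma\cup Q_m$ and crystalline of a fixed regular weight. The $2r$ places of $F$ above $Q_m$ form a Taylor--Wiles set which kills the dual Selmer group. Let $s$ be the number of places of $F$ above $S_2\cup\Sigma$. The product of the local lifting rings at these places is flat of relative dimension $n^2s+n(n-1)f$; see \cite{Ki,Sh}. The framed deformation ring has $2nr-n^2f$ generators over it \cite[\S6.2]{ACC}, and there are $n^2s-1$ framing variables. So the patched unframed ring $R_\infty$ satisfies
$$\dim R_\infty\otimes k\leq2nr-l_0.$$
It is an algebra over $\OO[[\Z_\ell^{2nr}]]$. By Lemma \ref{delta}(a), it acts on $H_\infty/\mathcal I_\infty H_\infty$ compatibly with $\Lambda$. This proves the second claim.

For the first claim, use Lemmas \ref{boundary} and \ref{pink}. At a place of $Q_m$, the geometric lemma and (G1) show that only one Weyl element contributes to the chosen ordering of eigenvalues. So $B_{Q_m}^\nu\otimes k$ is a finite sum, indexed independently of $m$, of Taylor--Wiles complexes for $\GL_n$ of weight $\lambda_1$. By (G1) and (G2), the deformation rings act on these up to nilpotent ideals of bounded exponent. As in \cite[\S6.4]{ACC}, the module $H^*(B_\infty^\nu\otimes_Rk)$ therefore has a finite filtration by $R_\infty$-modules.
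\end{proof}

Let $\fa\subset\Lambda$ be an ideal of height at least $l_0$. Since $\Lambda$ is Cohen--Macaulay, we have the following bound on local cohomology:
\begin{equation}\label{depth}
\text{if $C$ is perfect of Tor-amplitude $\geq-d$, then $H^i_\fa(C)=0$ for $i<l_0-d$.}
\end{equation}
By the minimality of $q$, the complex $B_\infty^\nu$ has Tor-amplitude $\geq q-h$. By (\ref{range}), (\ref{depth}) and Lemma \ref{small}, it has no cohomology in degrees $\leq0$. Hence $C_{!,\infty}^\nu$ is a resolution of $H_\infty^\nu$, which has projective dimension at most $h-q-1$.

The connecting map is injective on $H^{q-h}(B\otimes R)$, because $q<h$. So (\ref{Y}) gives an embedding
\begin{equation}\label{tor}
Y\hookrightarrow\Tor^\Lambda_{h-q-1}(H_\infty^\nu,R).
\end{equation}
It is $\HH$-linear. A sequence $\delta=(\delta_m)$ of elements from Lemma \ref{delta}(b) acts on its image as $t^{A_0}$.

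\subsection{A first bound on $q$}

Let $d$ be the largest of the $d_v$. By Hypothesis \ref{h1} we have $n^2d<a\leq l_0$.

\begin{lem}\label{crude}
We have $q_0-q<n^2d$.
\end{lem}

\begin{proof}
Adding one place at a time, we find a set $J$ with $q<h_J\leq q+n^2d$. Then (\ref{range}) holds. If the lemma fails, then $h_J\leq q_0$, so $a_i=0$ for the index with $J_i=J$. The corresponding $\delta_m$ kills the faithful module $\fb_i$, so it kills $H_{Q_m}$. Hence $\delta$ kills $H_\infty$. By (\ref{tor}) we get $t^{A_0}Y=0$. This is impossible, since $Y$ is nonzero and free over $R$, and $e>A_0$.
\end{proof}

\subsection{The Koszul complex}

Now choose $J$ with $\sum_{v\in J}d_v=f/2$. Then $h=q_0+a$ and $a_1=a_2=a$. By Lemma \ref{crude},
$$a\leq h-q<a+n^2d\leq2a-1=l_0,$$
so (\ref{range}) holds. We treat the case $\nu=\nu_a$. In the other case, exchange the two blocks of $\rho$, which inverts all the $\nu_i$ and exchanges $\fb_1$ with $\fb_2$.

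Put $M_i=E_{ii}H_\infty$, so that $M_a=H_\infty^\nu$. For $i<a$ the character $\nu_i$ is not extreme, so $C_{!,\infty}^{\nu_i}\simeq C_{*,\infty}^{\nu_i}$ by Lemma \ref{pink}. This complex has Tor-amplitude $[0,0]$. Thus $M_i$ is free over $\Lambda$ for $i<a$. Moreover,
$$M_0\otimes_\Lambda R=H^{\nu_0}\otimes_\OO R,$$
where $H$ is taken at the base level.

Apply Lemma \ref{delta}(b) to $\fb_1$ at each level $Q_m$. We get sequences $b_1,\ldots,b_a$ and $\delta$. By Lemma \ref{ladder}, the $b_s$ define commuting maps $M_i\to M_{i+1}$. Form their Koszul complex, in degrees $-a,\ldots,0$:
$$\mathcal K=\big[\wedge^a\Z^a\otimes M_0\to\cdots\to\wedge^1\Z^a\otimes M_{a-1}\to M_a\big].$$
It is a complex of $\Lambda$-modules with actions of $T_\infty$ and $\HH$.

\begin{lem}\label{exact}
The cohomology of $\mathcal K$ is killed by $\delta^{a+1}$.
\end{lem}

\begin{proof}
A sequence $b'$ of elements of the modules $\fb_2$ defines maps $M_{i+1}\to M_i$. Combined with exterior multiplication by the $s$-th basis vector, these give a null-homotopy of $b_sb'\in T_\infty$ on $\mathcal K$. Every element of $\delta\mathcal I_\infty$ has the form $\sum_sb_sb_s'$. So $\delta\mathcal I_\infty$ kills $H^*(\mathcal K)$.

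Let $\fa\subset\Lambda$ be the annihilator of $H_\infty/\mathcal I_\infty H_\infty$, and let $U\subset\mathrm{Spec}\,\Lambda$ be the complement of its zero set. Since $H_\infty$ is a faithful finite $T_\infty$-module, a power of $\fa$ maps into $\mathcal I_\infty$. So $\delta$ kills the cohomology sheaves of $\mathcal K|_U$. They lie in $a+1$ degrees, and therefore $\delta^{a+1}$ kills $H^*(U,\mathcal K)$.

The complex $\mathcal K$ is perfect of Tor-amplitude $\geq q-h>-l_0$. By Lemma \ref{small} and (\ref{depth}), we have $H^i_\fa(\mathcal K)=0$ for $i\leq0$. Hence $H^i(\mathcal K)$ injects into $H^i(U,\mathcal K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\delta'=\delta^{(a+1)^2}$. By Lemma \ref{exact}, it kills the cohomology of $\mathcal K\otimes_\Lambda R$. Let $\mathcal K'$ be the complex of free modules obtained by deleting $M_a$, placed in degrees $1-a,\ldots,0$. Then $\mathcal K$ is the cone of $\mathcal K'\to M_a$. Put
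$$i=h-q-1=(a-1)+(q_0-q).$$
The map
$$\beta:H^{-i}(\mathcal K'\otimes_\Lambda R)\longrightarrow\Tor_i^\Lambda(M_a,R)$$
has kernel and cokernel killed by $\delta'$. So $\gamma(y)=\delta'\beta^{-1}(\delta'y)$ is a well-defined $\HH$-linear map in the opposite direction, and $\beta\gamma=\delta'^2$.

We claim that $\gamma(Y)=0$. If $q<q_0$, the source of $\beta$ is zero. If $q=q_0$, it is a submodule of $M_0\otimes_\Lambda R=H^{\nu_0}\otimes R$. This module is filtered by copies of $H^{\nu_0}\otimes k$, so by Proposition \ref{central} it has no nonzero degenerate submodule. Since $Y$ is degenerate in this case, the claim follows.

Therefore $t^{2A_0(a+1)^2}Y=0$, contrary to the choice of $e$. So (\ref{absurd}) is impossible. This proves (2), and it proves the vanishing in (1) below $q_0$.

The dual ideal $\m^\vee$ also satisfies Hypothesis \ref{h2}. At a non-Eisenstein ideal, cohomology agrees with compactly supported cohomology \cite[\S2.4]{ACC}. So the vanishing above $q_0+l_0$ follows by Poincar\'e duality.
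\end{proof}

\section{Whittaker expansions and level raising}

We keep the hypotheses of Theorem \ref{main}. Let $v\nmid\ell$ be split over $F^+$, and put $V=H^{q_0}(X_{K^v},\kb)_\m$. By Theorem \ref{main}(1), the cohomology in degree $q_0$ at level $K^vK_v$ is $V^{K_v}$.

Torsion classes have no Fourier expansion in the usual sense. The following statement is a substitute for the $q$-expansion principle. Let $V^{(n)}$ be the Whittaker coinvariants of $V$ with respect to a non-degenerate character $\psi_v$ of the upper unipotent subgroup $N_v$.

\begin{cor}
The natural map $V\to\Ind_{N_v}^{\GL_n(F_v)}(\psi_v\otimes V^{(n)})$ is injective.
\end{cor}

\begin{proof}
The Whittaker functor is exact, so the kernel has no Whittaker coinvariants. If the kernel were nonzero, it would contain an irreducible submodule, since $V$ is admissible. That submodule would be generic by Theorem \ref{main}.
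\end{proof}

\begin{cor}
Let $\varphi\in V$ be a nonzero spherical Hecke eigenvector. Then the generic constituent of the corresponding unramified principal series is a submodule of the span of $\varphi$. In particular, suppose that the Satake parameter is $\alpha(1,q_v,\ldots,q_v^{n-1})$ and that $q_v$ has order greater than $n$ modulo $\ell$. Then $V$ contains an unramified twist of the Steinberg representation.
\end{cor}

\begin{proof}
The span has finite length, and all its constituents have the supercuspidal support of the principal series. Exactly one irreducible representation with this support is generic. Apply Theorem \ref{main} to an irreducible submodule of the span.
\end{proof}

Finally, we recover the original form of the lemma.

\begin{cor}
Let $n=2$ and $K_v=\GL_2(\OO_v)$. Then the sum of the two degeneracy maps,
$$H^{q_0}(X_K,\kb)_\m^{\oplus2}\longrightarrow H^{q_0}(X_{K_0(v)},\kb)_\m,$$
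is injective.
\end{cor}

\begin{proof}
A nonzero element of the kernel gives a nonzero vector of $V$ fixed by two adjacent maximal compact subgroups, and hence by $\SL_2(F_v)$. Its span contains a character of $\GL_2(F_v)$, which is not generic.
\end{proof}

\end{document}
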